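\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tf}{\tilde{f}}
\newcommand{\tg}{\tilde{g}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\ty}{\tilde{y}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Rigidity of commuting toral endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that two commuting smooth self-coverings of $\T^n$ of coprime degrees, both homotopic to linear expanding maps, are simultaneously smoothly conjugate to affine maps. No hyperbolicity and no invariant volume is assumed. For such pairs, in every dimension, the expansion required by the rigidity theorem of Spatzier and Yang is thus a consequence of the action in the fundamental group.
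\end{abstract}

\maketitle

\section{Introduction}

Hyperbolicity and commutation are the two standing ingredients of global rigidity. A single expanding or Anosov map of a torus is conjugate to its linear part, but seldom smoothly, whereas two independent commuting maps have no such freedom. For Anosov actions on tori and nilmanifolds this was proved by Rodriguez Hertz and Wang \cite{RHW}, following Fisher, Kalinin and Spatzier \cite{FKS}. Spatzier and Yang \cite{SY} proved it for abelian semigroups that contain an expanding map. All these theorems start from a uniformly hyperbolic element. Kalinin and Katok \cite{KK} began the study of what survives when only the homotopy classes of the maps are prescribed, as part of a programme described in \cite{KKRH}. For diffeomorphisms, an absolutely continuous invariant measure is obtained in \cite{KK, KRH}, provided that the Lyapunov exponents of the linear action are simple and pairwise non-proportional. Smooth conjugacy is too much to ask there, because a periodic orbit can be blown up in the manner of Katok and Lewis \cite{KL}. For non-invertible maps the question has, as far as we know, remained open, even for two maps of $\T^2$ homotopic to multiplication by $2$ and by $3$. The present work answers it for coverings of coprime degrees. The answer is full smooth rigidity, in every dimension, and multiple exponents and Jordan blocks are allowed.

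Coverings also do better than diffeomorphisms in the work of Andersson \cite{And}, who showed that an area preserving covering of $\T^2$ of degree at least two is transitive unless its linear part has an eigenvalue $\pm 1$. His idea is that an invariant open set must receive all the sheets of the covering. It therefore cannot be an island, and a count of sheets shows that it cannot be a band either. Our proof shares his emphasis on sheets, and its two steps loosely resemble his. If one of our maps fails to expand somewhere, then the failure is copied to every sheet of every iterate of the other map. So it is carried by a measure that gives all sheets the same weight. We then show that the Pesin discs of such a measure receive too many sheets to have smaller dimension than their linear counterparts. This leaves no room for the direction that failed to expand.

Several ideas are borrowed. Averaging a measure while keeping hold of a Lyapunov exponent is the method of Brown, Fisher and Hurtado \cite{BFH}. Symmetries of a leaf obtained by moving along the kernel of an exponent go back to Katok and Spatzier \cite{KS}. Our use of entropy is a finite substitute for a theorem of Ledrappier and Young \cite{LY}, with a choice of scale like Tao's \cite{Tao}. Finally, Lemma \ref{models} makes flows out of maps close to the identity, as Nakai does \cite{Nak}, and is a relative of the theorem that smoothly homogeneous compacta are manifolds \cite{RSS}.

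One may ask how far the hypotheses can be relaxed. Some independence is clearly needed. Let $g_1$ be a covering of the circle of degree three with an attracting fixed point. It commutes with itself, and it is not conjugate to an affine map. The maps $(x,y) \mapsto (2x,y)$ and $(x,y) \mapsto (3x,g_1(y))$ commute and have coprime degrees, so an eigenvalue $1$ has to be excluded here just as in \cite{And}. We do not know whether coprimality can be replaced by the mere absence of rank one factors, and we do not treat nilmanifolds.

\section{The result}

Let $\T^n = \R^n/\Z^n$, $n \geq 1$. In this paper an \emph{endomorphism} is a $C^\infty$ local diffeomorphism of $\T^n$, and hence a finite covering. Its \emph{linear part} is the integer matrix by which it acts on $\pi_1(\T^n) = \Z^n$. Its \emph{degree} is its number of sheets, which is the modulus of the determinant of that matrix.

\begin{definition}
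An endomorphism $g$ is expanding if there is $j \geq 1$ such that $\|Dg^j(x)^{-1}\| < 1$ for every $x$. A matrix is expanding if all its eigenvalues have modulus larger than one.
\end{definition}

\begin{theorem}\label{main}
Let $f$ and $g$ be commuting endomorphisms of $\T^n$ with coprime degrees and with linear parts $A$ and $B$. Suppose that $B$ is expanding and that no eigenvalue of $A$ is an algebraic unit. Then $g$ is expanding, and there is a $C^\infty$ diffeomorphism $h$ of $\T^n$ such that $hfh^{-1}$ and $hgh^{-1}$ are affine.
\end{theorem}

The condition on $A$ says that no non-constant factor in $\Z[x]$ of its characteristic polynomial has constant term $\pm 1$. It holds in each of the following cases:
\begin{enumerate}
\item $A$ is expanding;
\item $|\det A| \geq 2$ and the characteristic polynomial of $A$ is irreducible;
\item $n = 2$, $|\det A| \geq 2$, and $\pm 1$ are not eigenvalues of $A$.
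\end{enumerate}
The last of these is the hypothesis of \cite{And}. The simplest instance of the theorem reads as follows.

\begin{corollary}
Let $d_1, d_2 \geq 2$ be coprime. If two commuting endomorphisms $f,g$ of $\T^n$ are homotopic to multiplication by $d_1$ and by $d_2$, then there are smooth coordinates in which $f(x) = d_1x+b$ and $g(x) = d_2x$.
\end{corollary}

Theorem \ref{main} can also be read as an obstruction. A single non-repelling periodic point prevents $g$ from commuting with any $f$ as above. The new assertion is that $g$ is expanding; smoothness then comes from \cite{SY}.

A few conventions will be in force throughout. The letters $f,g,A,B$ are as in Theorem \ref{main}, and $d = |\det A|$. We fix lifts $\tf, \tg$ to $\R^n$. They are diffeomorphisms, $\tf\tg - \tg\tf$ is a constant in $\Z^n$, and $AB = BA$. The lift of a point $x$ to $[0,1)^n$ is written $\tx$. Closed balls are written $\BB(z,R)$, or $\BB(R)$ if $z=0$.

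\section{Balanced invariant measures}

The first lemma is classical \cite{Shub}. We recall the proof to see that it also covers $f$.

\begin{lemma}\label{semiconjugacy}
There are $\beta \in (0,1]$ and $H: \R^n \to \R^n$ such that $H - \id$ is $\Z^n$-periodic and $\beta$-H\"older, $H\tg = BH$, and $H\tf - AH$ is constant.
\end{lemma}

\begin{proof}
Put $H = \id + \sum_{j \geq 0} B^{-j-1}(\tg - B)\circ \tg^j$, so that $H\tg = BH$. The terms are periodic and exponentially small, and their Lipschitz constants grow at most exponentially. So the sum is H\"older. The function $u = H\tf - AH$ is periodic, and $u\tg = Bu+v$ with $v = \tf\tg - \tg\tf$. Hence $u' = u - (I-B)^{-1}v$ is bounded and satisfies $u'\tg = Bu'$. As $B$ is expanding, $u' = 0$.
\end{proof}

The next lemma describes the sheets of $f^m$.

\begin{lemma}\label{sheets}
Let $x \in \T^n$ and $m \geq 1$.
\begin{enumerate}
\item $H$ maps the set of all lifts of points of $f^{-m}(x)$ bijectively onto a coset of $A^{-m}\Z^n$.
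\item $g$ maps $f^{-m}(x)$ bijectively onto $f^{-m}(g(x))$.
\item The covering radius of the lattice $A^{-m}\Z^n$ is $O(2^{-m/n})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lifts in question are the points $\tf^{-m}(\tx+v)$, $v \in \Z^n$. Their images under $H$ are $A^{-m}v$ plus a constant. This proves (1).

Suppose that $y,y' \in f^{-m}(x)$ and $g(y) = g(y')$. Then $z = H(\ty') - H(\ty)$ satisfies $A^mz \in \Z^n$ and $Bz \in \Z^n$. Since $\det A$ and $\det B$ are coprime, $z \in \Z^n$. Thus $H(\ty+z) = H(\ty')$, and $y = y'$ by (1). Both fibres have $d^m$ points, so (2) follows.

The dual of $A^{-m}\Z^n$ is $M^m\Z^n$, where $M$ is the transpose of $A$. Let $v = M^mv'$ with $0 \neq v' \in \Z^n$. Let $U$ be the span of the vectors $M^jv'$, $j \geq 0$, and let $q = \dim U$. Then
\[
v \wedge Mv \wedge \dots \wedge M^{q-1}v = \det(M|U)^m \; v' \wedge Mv' \wedge \dots \wedge M^{q-1}v'.
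\]
The integer $\det(M|U)$ is a product of eigenvalues of $A$, so its modulus is at least two. The last multivector is integral and non-zero. Hence $|v|$ is at least a constant times $2^{m/n}$. Now (3) follows from the transference theorem \cite[Chapter XI]{Cas}: the covering radius of a lattice, multiplied by the length of the shortest non-zero dual vector, is bounded in terms of $n$.
\end{proof}

Given a probability measure $\nu$ on $\T^n$, we spread it evenly over the sheets of $f$ by setting
\[
\int \varphi \, d(f^\sharp\nu) = \int \frac1d \sum_{f(y) = x} \varphi(y) \, d\nu(x).
\]

\begin{definition}
A probability measure $\mu$ is balanced if $f^\sharp\mu = \mu$.
\end{definition}

Since $f_\ast f^\sharp \nu = \nu$, balanced measures are $f$-invariant. The following is our counterpart of the fact that invariant islands do not exist.

\begin{proposition}\label{bad measure}
If $g$ is not expanding, then there is a balanced $g$-invariant measure $\mu$, ergodic for the semigroup generated by $f$ and $g$, for which $g$ has a non-positive Lyapunov exponent.
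\end{proposition}

\begin{proof}
The functions $\varphi_j = \log\|(Dg^j)^{-1}\|$ form a subadditive sequence over $g$. For a $g$-invariant probability $\nu$ put
\[
\lambda(\nu) = \lim_j \frac1j \int \varphi_j \, d\nu = \inf_j \frac1j \int \varphi_j \, d\nu.
\]
Then $\lambda$ is affine and upper semicontinuous, and $-\lambda(\nu)$ is the integral of the smallest exponent. The maximum of $\lambda$ equals $\lim \frac1j \max \varphi_j$ by \cite{Sch}. Hence the compact convex set $\{\lambda \geq 0\}$ is non-empty.

By Lemma \ref{sheets}(2), $f^\sharp$ commutes with $g_\ast$, so it preserves $g$-invariance. Differentiating $g^jf = fg^j$ shows that $|\varphi_j \circ f - \varphi_j|$ is bounded independently of $j$. Therefore $\lambda(f^\sharp\nu) = \lambda(\nu)$. The Markov--Kakutani theorem now gives a balanced measure in $\{\lambda \geq 0\}$.

Let $\mu$ be an extreme point of the set of balanced $g$-invariant measures at which $\lambda$ is largest. The normalized restriction of $\mu$ to a set invariant under $f$ and $g$ is again balanced and $g$-invariant. So $\mu$ is ergodic. The smallest exponent of $g$ is invariant under both maps, and hence equals $-\lambda(\mu) \leq 0$ almost everywhere.
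\end{proof}

From now on $\mu$ is a balanced, $g$-invariant and ergodic measure. Let $\Omega$ be the space of arrays $x = (x_a)_{a \in \Z^2}$ of points of $\T^n$ with
\[
f(x_a) = x_{a+(1,0)}, \qquad g(x_a) = x_{a+(0,1)}.
\]
The group $\Z^2$ acts by $(\sigma^ax)_b = x_{a+b}$, and $\mu$ lifts to an ergodic invariant measure $\hat\mu$ on $\Omega$. Let $\cA_m$ be the $\sigma$-algebra generated by the coordinates $x_{(m,j)}$, $j \in \Z$. These coordinates determine every $x_a$ with $a_1 \geq m$.

\begin{lemma}\label{uniform}
If $a_1 \leq m$, then the conditional law of $x_a$ given $\cA_m$ is uniform on $f^{-(m-a_1)}(x_{(m,a_2)})$.
\end{lemma}

\begin{proof}
Let $j \leq a_2$. Since $\mu$ is balanced, given $x_{(m,j)}$ the point $x_{(a_1,j)}$ is uniform on the corresponding fibre of $f^{m-a_1}$. By Lemma \ref{sheets}(2), the same is true of its image $x_a$ under $g^{a_2-j}$. As $j \to -\infty$, the $\sigma$-algebras generated by $x_{(m,j)}$ increase to $\cA_m$.
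\end{proof}

\section{Lyapunov discs}\label{discs}

For $x \in \Omega$ put
\[
F^{(1,0)}_x(z) = \tf(\tx_0+z) - \tf(\tx_0), \qquad F^{(0,1)}_x(z) = \tg(\tx_0+z) - \tg(\tx_0).
\]
Because $\tf\tg - \tg\tf$ is constant, these maps generate a cocycle of diffeomorphisms of $\R^n$ fixing the origin, with $F^{a+b}_x = F^a_{\sigma^bx} \circ F^b_x$ for $a,b \in \Z^2$. We write $M^a = A^{a_1}B^{a_2}$.

The \emph{slope} of a joint eigenvalue $(\alpha,\alpha')$ of $(A,B)$ is $\log|\alpha|/\log|\alpha'|$. Grouping joint generalized eigenspaces by slope gives an invariant splitting $\R^n = \bigoplus V_\kappa$. Fix a slope $\kappa$ and put
\[
V = V_\kappa, \qquad k = \dim V, \qquad \chi(a) = \kappa a_1 + a_2.
\]
The logarithms of the moduli of the eigenvalues of $M^a|V$ are positive multiples of $\chi(a)$. Let $H^\kappa$ be the $V$-component of $H$, and let $H_x(z) = H^\kappa(\tx_0+z) - H^\kappa(\tx_0)$. Lemma \ref{semiconjugacy} gives
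\begin{equation}\label{equivariance}
H_{\sigma^ax} \circ F^a_x = M^aH_x.
\end{equation}

The multiplicative ergodic theorem for $\Z^2$, applied to $DF^a_x(0)$, gives an invariant splitting $\R^n = \bigoplus E^i_x$ whose exponents are linear functionals $\chi_i$ of $a$. Let $E_x$ be the sum of those $E^i_x$ for which $\chi_i$ is a positive multiple of $\chi$. Let $E'_x$ be the sum of the others, and put $w = \dim E_x$, which could a priori be zero. Our goal, reached in Section \ref{proof}, is to show that $w \geq k$.

The following is the standard construction of coarse Lyapunov manifolds \cite{KKRH, BRW}. We recall how it goes, since $\Omega$ is not a manifold.

\begin{proposition}\label{pesin}
Let $\tau > 0$ and $r \geq 2$. There is a measurable function $K \geq 1$ on $\Omega$ with $K(\sigma^ax) \leq e^{\tau|a|}K(x)$, and for almost every $x$ there is a smooth map $\gamma_x$ from the ball of radius $1/K(x)$ in $E_x$ to $E'_x$, such that:
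\begin{enumerate}
\item the projections onto the $E^i_x$ have norm at most $K(x)$, and
\[
\|DF^a_x(0)|E^i_x\| \leq K(x)e^{\chi_i(a)+\tau|a|};
\]
\item $\gamma_x(0) = 0$, $D\gamma_x(0) = 0$ and $\|\gamma_x\|_{C^r} \leq K(x)$;
\item for $|a| = 1$, the map $F^a_x$ sends the graph of $\gamma_x$ over the ball of radius $K(x)^{-2}$ into the graph of $\gamma_{\sigma^ax}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Item (1) is the multiplicative ergodic theorem with tempered constants. Choose $b,b' \in \Z^2$ with directions close to $(1,-\kappa)$ and $-(1,-\kappa)$, and with $\chi(b), \chi(b') < 0$. Then $\chi_i(b)$ and $\chi_i(b')$ are both negative exactly when $\chi_i$ is a positive multiple of $\chi$.

In Lyapunov norms, and after rescaling by a tempered factor, the maps $F^b$ along an orbit are $C^r$ close to their linear parts on the unit ball. The Hadamard--Perron theorem (\cite[Theorem 6.2.8]{KH}, \cite[Chapter 7]{BP}) gives local stable manifolds, which in the original coordinates are graphs of tempered size and tempered $C^r$ norm. They consist of the nearby points whose forward orbits stay in the charts and converge exponentially to the origin. So, on balls of tempered radius, they are preserved by the Lipschitz maps $F^a$, which commute with $F^b$. Restrict the cocycle to these manifolds and repeat the construction with $b'$. The resulting manifolds are tangent to $E_x$, and they are the required graphs.
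\end{proof}

Write $\iota_x(\xi) = \xi + \gamma_x(\xi)$, and let $\Pi_x$ be the projection onto $E_x$ along $E'_x$. Put
\[
P^a_x = \Pi_{\sigma^ax} \circ F^a_x \circ \iota_x, \qquad \eta_x = H_x \circ \iota_x.
\]
As long as an orbit stays close enough to the origin for (3) to apply, $P$ is a cocycle, and \eqref{equivariance} becomes
\begin{equation}\label{eta}
\eta_{\sigma^ax} \circ P^a_x = M^a\eta_x.
\end{equation}

We now introduce a large integer $m$, and call a quantity \emph{tame} if it is at most $e^{o(m)}$. Let $\tau \to 0$ and $r \to \infty$ slowly enough as $m \to \infty$. We obtain sets of \emph{good} points, of measure tending to one, such that $K(\sigma^ax)$ is tame for good $x$ and $|a| = O(m)$. In particular, the derivatives of $\gamma_{\sigma^ax}$ of each fixed order are tame. All bounds are uniform over good points. A vector is \emph{small} if its norm is at most $1/L$, for a tame $L$ that we are free to enlarge finitely many times.

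Choose $c \in (0,1)$ with the following two properties. Every exponent on $E$ and on $V$ is at least $2c$ times $\chi$, as a multiple of $\chi$. And $|\chi_i(1,-\kappa)| \geq 2c$ whenever $\chi_i$ is not a real multiple of $\chi$. Fix a small $\eps > 0$ and put
\[
p(u) = (u, \lfloor -(\kappa+\eps)u \rfloor), \qquad \bar a = (m, \lfloor -\kappa m \rfloor).
\]
Thus $\chi(p(u)) = -\eps u + O(1)$ and $\chi(\bar a) = O(1)$. The letter $C$ stands for constants independent of $\eps$ and $m$, which may change from line to line. Terms $o(m)$ and $o(1)$ refer to $m \to \infty$ with $\eps$ fixed.

\begin{lemma}\label{along}
Let $x$ be good and let $|a| = O(m)$.
\begin{enumerate}
\item The map $P^{\bar a}_{\sigma^ax}$ and its inverse are defined at small points, and have tame derivatives of every order there.
\item Let $0 \leq u,u' \leq m$, and let $\xi$ lie in the space $E$ at $\sigma^{a+p(u)}x$. Put $\lambda = e^{-2c\eps(u'-u)}$ if $u' \geq u$, and $\lambda = e^{C\eps(u-u')}$ if $u' < u$. If $\max(1,\lambda)\xi$ is small, then $P^{p(u')-p(u)}(\xi)$ is defined and has norm at most $e^{o(m)}\lambda|\xi|$.
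\end{enumerate}
\end{lemma}

\begin{proof}
In (1) follow the path $(u,\lfloor -\kappa u \rfloor)$, on which $\chi$ is bounded, and in (2) follow $p$. Each map is then a composition of at most $m$ maps $P_j$ with tame derivatives. By Proposition \ref{pesin}(1), a product of consecutive linear parts $DP_j(0)$ is tame in case (1), and is at most a tame multiple of the corresponding $\lambda$ in case (2).

We have $\|DP_j(\xi) - DP_j(0)\| \leq L|\xi|$ with $L$ tame. So, as long as the orbit is small, Gronwall's inequality shows that products of the derivatives along the orbit obey the same bounds, up to a factor of two. By induction the orbit remains small. This proves (2) and the first order part of (1). A higher derivative of the composition is a sum of polynomially many terms, each made of boundedly many such products and derivatives of single maps $P_j$. It is therefore tame.
\end{proof}

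Next we compare the discs of two nearby orbits. Let $e = p(u+1) - p(u)$. Suppose that $y_a = x_a + \Delta$ and $y_{a+e} = x_{a+e} + \Delta'$ with $\Delta, \Delta'$ small. Then
\begin{equation}\label{branch}
F^e_{\sigma^ax}(\Delta+z) = \Delta' + F^e_{\sigma^ay}(z) \quad \text{for all } z.
\end{equation}
Indeed, $e = (1,-j)$ with $j$ bounded. If $j \leq 0$, the identity is immediate from the definition of $F$. If $j > 0$, then $F^{(1,0)}(\Delta)$ and $F^{(0,j)}(\Delta')$ are short vectors that both represent $y_{a+(1,0)} - x_{a+(1,0)}$. So they are equal, and \eqref{branch} follows on applying $F^{(0,j)}$ to both sides.

Fix $\rho$ such that $1/\rho$ is a tame integer, much larger than the tame constants below, which do not depend on $\rho$. Consider integers $s,u_0,u_2$ with $s/m$ bounded away from zero and $0 \leq u_0 \leq u_2 - 2s$, $u_2 \leq m$. Put
\[
u_1 = u_0 + \lceil \eps s \rceil, \qquad \delta = e^{-c\eps s}.
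\]
Note that tame quantities are $\delta^{-o(1)}$.

\begin{definition}
Let $b \in \{0,\bar a\}$. Two good points $x,y$ are companions along $b+p$ if the distance between $x_{b+p(u)}$ and $y_{b+p(u)}$ is at most $\sqrt n\rho$ for $u_0 \leq u \leq u_2$, and at most $\sqrt n\delta$ for $u = u_2$.
\end{definition}

\begin{lemma}\label{companions}
Let $x,y$ be companions along $b+p$. Let $x',y'$ be their images under $\sigma^{b+p(u_1)}$, and let $\Delta$ be the small vector with $y'_0 = x'_0 + \Delta$. On the ball of radius $\delta^{C\eps}$ in $E_{y'}$, the map
\[
\theta(\xi) = \Pi_{x'}(\Delta + \iota_{y'}(\xi))
\]
has tame derivatives of every order, $(D\theta)^{-1}$ is tame, and
\begin{equation}\label{transition}
|\eta_{x'} \circ \theta - \eta_{y'} - H_{x'}(\Delta)| \leq \delta^{\beta-o(1)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be in the ball. Follow $\iota_{y'}(\xi)$ under the cocycle of $y$, backward to time $u_0$ and forward to time $u_2$. Going backward costs a factor $e^{C\eps^2s+o(m)}$, which is absorbed by the radius of the ball. So, by Lemma \ref{along}(2), this orbit stays within $\rho$ of the origin, and at time $u_2$ it is within $\delta$. Add to it the small vectors $y_{b+p(u)} - x_{b+p(u)}$. By \eqref{branch} we obtain an orbit $z_u$ of the cocycle of $x$, with
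\[
|z_u| \leq C\rho, \qquad |z_{u_2}| \leq C\delta, \qquad z_{u_1} = \Delta + \iota_{y'}(\xi).
\]

Write $z_u = \iota(\Pi z_u) + v_u$ with $v_u \in E'$. The graphs are invariant and are tangent to $E$ at the origin. Hence, with $L$ tame,
\[
|v_{u+1} - \Lambda_uv_u| \leq L\rho|v_u|,
\]
where $\Lambda_u$ is the restriction to $E'$ of the derivative at the origin. Split $E' = E^- \oplus E^+$, where $E^-$ collects the exponents with $\chi_i(1,-\kappa) < 0$. For small $\eps$, these are contracted along $p$ at rate at least $c$. The exponents in $E^+$ either have $\chi_i(1,-\kappa) > 0$ or are non-positive multiples of $\chi$. So backward products of the $\Lambda_u$ are tame on $E^+$.

Put $\omega(u) = e^{-c(u-u_0)} + \delta$ and $S = \max |v_u|/\omega(u)$. Use variation of constants, forward from $u_0$ on $E^-$ and backward from $u_2$ on $E^+$. With a larger tame $L$, this gives
\[
|v_u| \leq L\omega(u) + L\rho S\Big( \sum_{u_0 \leq j<u} e^{-c(u-j)}\omega(j) + \sum_{u \leq j < u_2} \omega(j) \Big).
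\]
Every term in the two sums is at most $\omega(u)$. Thus $S \leq L + mL\rho S$, and $S \leq 2L$ by the choice of $\rho$. Since $\omega(u_1) \leq 2\delta$, we conclude that
\begin{equation}\label{close}
|\Delta + \iota_{y'}(\xi) - \iota_{x'}(\theta(\xi))| = |v_{u_1}| \leq \delta^{1-o(1)}.
\end{equation}

Now \eqref{transition} follows from the H\"older continuity of $H$ and the identity $H_{x'}(\Delta+z) = H_{x'}(\Delta) + H_{y'}(z)$. The derivatives of $\theta$ are tame by its definition. The vector in \eqref{close} has tame second derivatives in $\xi$, so by interpolation its first derivative is at most $\delta^{1/3}$. Thus $D\iota_{x'}D\theta$ is within $\delta^{1/3}$ of $D\iota_{y'}$. Since $\Pi_{y'}D\iota_{y'}$ is the identity, $(D\theta)^{-1}$ is tame.
\end{proof}

\section{Two auxiliaries}

The lemmas in this section involve no dynamics. We write $\Ent$ for Shannon entropy and $\MI$ for mutual information. If $(Q_u)$ is a sequence of random variables and $I$ is an interval of integers, then $Q_I = (Q_u)_{u \in I}$.

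\begin{lemma}\label{entropy}
Let $l \geq 4$ and $J = l^lJ_0$. Let $Q_0,\dots,Q_{J-1}$ be random variables with finitely many values, such that $\Ent(Q_I) \leq C|I|$ whenever $|I| \geq J_0$. Let $\cA$ be a $\sigma$-algebra. Then there are $s \geq J_0$ and an interval $I$ of length $ls$ with the following property. Given any $Y$ with $\Ent(Y) \leq Cs$, there are adjacent intervals $I' < I''$ in $I$ with $|I'| = s$, $|I''| \geq 3s$, $\max I'' = \max I$, and
\[
\MI\big(Q_{I'}\,;\,(Q_{I''},Y) \mid \cA\big) \leq \frac{2Cs}{l-3}.
\]
\end{lemma}

\begin{proof}
All entropies in this proof are conditional on $\cA$. For $0 \leq i \leq l$, divide $[0,J)$ into $l^i$ equal intervals $I$, and let $S_i$ be the sum of the $\Ent(Q_I)$. Since $0 \leq S_i \leq CJ$, there is $i < l$ with $S_{i+1} - S_i \leq CJ/l$. Put $s = J/l^{i+1}$. Some interval $I$ of the $i$th division then has consecutive pieces $I_1,\dots,I_l$ of length $s$ with $\sum_j \Ent(Q_{I_j}) - \Ent(Q_I) \leq Cs$. By the chain rule,
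\[
\sum_{j=1}^l \MI\big(Q_{I_j}\,;\,(Q_{I_{j+1}},\dots,Q_{I_l},Y)\big) = \sum_{j=1}^l \Ent(Q_{I_j}) - \Ent(Q_I \mid Y) \leq 2Cs.
\]
Take $I' = I_j$, where $j \leq l-3$ gives the smallest term.
\end{proof}

A H\"older map can raise dimension, as the Peano curve does. The second lemma says that it cannot do so if too many translations of the target are realized, even approximately, by smooth maps of the source. We consider a sequence of numbers $\delta \to 0$, together with objects that depend on the term of the sequence, and we omit the index. A quantity is \emph{moderate} if it is at most $\delta^{-o(1)}$.

\begin{definition}
A $(w,k)$-model consists of a sequence $\delta \to 0$, a moderate $L \geq 2$, a map $\eta: \BB(1) \subset \R^w \to \R^k$, a set $T \subset \R^k$ of outer measure at least $1/L$, and smooth maps $\phi_t: \BB(1/L) \to \BB(1/2)$ for $t \in T$, such that:
\begin{enumerate}
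\item $|\eta(z) - \eta(z')| \leq L|z-z'|^\beta$;
\item $\|(D\phi_t)^{-1}\| \leq L$, and $\sup_t \|\phi_t\|_{C^r}$ is moderate for each $r$;
\item $|\eta \circ \phi_t - \eta - t| \leq \delta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{models}
If a $(w,k)$-model exists, then $w \geq k$.
\end{lemma}

\begin{proof}
If $w = 0$ and $k \geq 1$, then (3) gives $T \subset \BB(\delta)$, so $T$ has too little measure. It is therefore enough to turn a $(w,k)$-model with $w,k \geq 1$ into a $(w-1,k-1)$-model. We find a symmetry close to the identity, regard it as a flow, and pass to the quotient. Note that $T \subset \BB(L+1)$.

\emph{A symmetry close to the identity.} Fix $r \geq 4$. Let $D$ be the dimension of the space of $r$-jets at the origin of maps $\R^w \to \R^w$. Define $R$ by $R^{(r+4)D} = \delta^{\beta/2}$, so that moderate quantities are $R^{-o(1)}$. Far enough along the sequence, the jets of the $\phi_t$ fall into at most $R^{-(r+1)D}$ classes of diameter $R^r$. The parameters of one class have outer measure at least $R^{(r+2)D}$. So this class contains $t_1,t_2$ with $|t_2-t_1| \geq R^{(r+3)D}$.

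By Taylor's formula and the inverse function theorem, $\psi = \phi_{t_1}^{-1} \circ \phi_{t_2}$ is defined on $\BB(R)$ and has moderate derivatives, and
\[
\zeta := \sup_{\BB(R)}|\psi - \id| \leq R^{r-1}.
\]
Property (3) gives
\begin{equation}\label{psi}
|\eta \circ \psi - \eta - (t_2-t_1)| \leq 2\delta.
\end{equation}
Hence $L\zeta^\beta \geq R^{(r+3)D} - 2\delta$, which implies that $\zeta \geq \delta^{1/2}$.

For each $r$, select one term of the sequence, so far out that all of this holds and that the moderate bounds involving at most $r$ derivatives are smaller than $1/R$. Along the selected terms, $1/R$ and all the previous moderate quantities are $\zeta^{-o(1)}$. For the rest of the proof, \emph{moderate} refers to $\zeta$ instead of $\delta$.

\emph{The flow.} Let $X = (\psi - \id)/\zeta$, so that $\sup|X| = 1$ on $\BB(R)$. For $i<j$, the Landau--Kolmogorov inequality gives
\[
\|D^iX\| \leq C_{ij}\big(R^{-i} + \|D^jX\|^{i/j}\big) \leq \zeta^{-i/j-o(1)}.
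\]
Since $j$ is arbitrary, $X$ has moderate derivatives of every order. In particular $|X| \geq 1/2$ on a ball $\BB(z_0,R_1) \subset \BB(R)$ with $1/R_1$ moderate. Let $\Sigma$ be the hyperplane through $z_0$ orthogonal to $X(z_0)$. Choose $R_2 \ll R_1$, with $1/R_2$ moderate, so that the projection $\pi: \BB(z_0,R_2) \to \Sigma$ along the flow of $X$ is defined and $D\pi$ is within $1/10$ of the orthogonal projection. The map $\pi$ has moderate derivatives.

Now $\psi = \id + \zeta X$ is a step of Euler's method for $X$. So, for $z \in \BB(z_0,R_2)$, at most $1/\zeta$ iterations of $\psi$ take one of the points $z, \pi(z)$ to within $\zeta^{1-o(1)}$ of the other. Let $N$ be the orthogonal projection of $\R^k$ onto $(t_2-t_1)^\perp$. By \eqref{psi}, each iteration changes $N\eta$ by at most $2\delta \leq 2\zeta^2$. Together with (1), this yields
\begin{equation}\label{flat}
|N\eta \circ \pi - N\eta| \leq \zeta^{\beta-o(1)} \quad \text{on } \BB(z_0,R_2).
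\end{equation}

\emph{The quotient.} Sort the parameters $t$ by the $1$-jet of $\phi_t$ at $z_0$, using a moderate number of sufficiently fine classes. We obtain a set $T' \subset T$ whose outer measure has moderate reciprocal, a point $t_0 \in T'$, and a radius $R_3$ with $1/R_3$ moderate, with the following property. For $t \in T'$, the map $\phi_{t_0}^{-1} \circ \phi_t$ sends $\BB(z_0,R_3)$ into $\BB(z_0,R_2/10)$, and its derivative there is within $1/10$ of the identity. On $\Sigma$, put
\[
\bar\eta = N\eta, \qquad \bar\phi_t = \pi \circ \phi_{t_0}^{-1} \circ \phi_t.
\]
The maps $\bar\phi_t$ have moderate derivatives, and $\|(D\bar\phi_t)^{-1}\| \leq 2$. By (3) and \eqref{flat},
\[
|\bar\eta \circ \bar\phi_t - \bar\eta - N(t-t_0)| \leq \zeta^{\beta-o(1)}.
\]
The $(k-1)$-dimensional outer measure of $N(T'-t_0)$ is at least the outer measure of $T'$ divided by $2L+2$. Rescaling $\Sigma \cap \BB(z_0,R_2)$ to the unit ball, we obtain a $(w-1,k-1)$-model, with $\zeta^{\beta/2}$ in the role of $\delta$.
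\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We return to the setting of Section \ref{discs}. The following count of sheets is the heart of the proof.

\begin{proposition}\label{dimension}
For every ergodic, balanced, $g$-invariant measure and every slope $\kappa$, we have $w \geq k$.
\end{proposition}

\begin{proof}
Fix a small $\eps$ and let $m$ be large. We look for many sheets of $f^m$ that are companions of one another, and turn each of them into a symmetry of one disc.

\emph{Choosing the times.} Let $Q_u(x)$ be the cube of the grid $\rho\Z^n$ that contains $\tx_{p(u)}$. The steps of $p$ are bounded, so once $Q_u$ is known there are only boundedly many possibilities for $Q_{u+1}$. Hence $\Ent(Q_I) \leq n\log(1/\rho) + C|I|$, where the first term is $o(m)$.

Take $l$ large, depending on $\eps$, and let $J_0 = \lfloor m/(2l^l) \rfloor$. Apply Lemma \ref{entropy} with $\cA = \cA_m$. It provides $s \geq J_0$ and $I \subset [0,m/2]$. Put $u_2 = \max I$ and $\delta = e^{-c\eps s}$. Let $Y(x)$ be the cube of the grid $\delta\Z^n$ that contains $\tx_{p(u_2)}$. Then $\Ent(Y) \leq Cs$, so we obtain intervals $I' = [u_0-s,u_0)$ and $I'' = [u_0,u_2]$, with $u_2 \geq u_0 + 2s$, such that
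\begin{equation}\label{independent}
\MI\big(Q_{I'}\,;\,(Q_{I''},Y) \mid \cA_m\big) \leq \eps^2s.
\end{equation}

\emph{Counting the sheets.} Divide $V$ into cubes of side $\delta$, and let $Z(x)$ be the cube that contains $H^\kappa(\tx_{p(u_0)})$. It takes $O(\delta^{-k})$ values.

By Lemmas \ref{uniform} and \ref{sheets}(1), given $\cA_m$ the point $H(\tx_{p(u_0)})$ is uniformly distributed on $d^{m-u_0}$ points of a coset of $A^{-(m-u_0)}\Z^n$. These points lie in a fixed bounded set, and the probability of each equals the volume of its Voronoi cell. Since $m-u_0 \geq m/2$ and $\eps$ is small, Lemma \ref{sheets}(3) shows that the cells have diameter at most $\delta$. So each value of $Z$ has conditional probability $O(\delta^k)$, and
\begin{equation}\label{spread}
\Ent(Z \mid \cA_m) \geq k\log(1/\delta) - O(1).
\end{equation}

Suppose that $x$ and $y$ have the same $Q_u$ for $u_0-s \leq u \leq u_0$. By \eqref{branch}, the vectors $\ty_{p(u)} - \tx_{p(u)}$ form an orbit of the cocycle of $x$. So \eqref{equivariance} gives
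\[
|H^\kappa(\ty_{p(u_0)}) - H^\kappa(\tx_{p(u_0)})| \leq C\,\|M^{p(u_0)-p(u_0-s)}|V\| \leq e^{-2c\eps s+o(m)} \leq \delta.
\]
Thus $(Q_{I'},Q_{u_0})$ determines $Z$ up to $3^k$ possibilities. Since $\Ent(Q_{u_0}) = o(m)$, it follows that $\Ent(Z \mid Q_{I'}) = o(m)$. Combining this with \eqref{independent} and \eqref{spread}, we get
\[
\Ent(Z \mid Q_{I''},Y,\cA_m) \geq k\log(1/\delta) - \eps^2s - o(m) \geq (k-C\eps)\log(1/\delta).
\]
The points that are not good have measure $o(1)$, so they contribute only $o(m)$ to this entropy. Consequently there is a set $\mathcal Y$ of at least $\delta^{-k+C\eps}$ good points, with distinct values of $Z$, that share the values of $Q_{I''}$, of $Y$, and of all the coordinates $x_{(m,j)}$.

Any two points of $\mathcal Y$ are companions along $p$. They are also companions along $\bar a + p$, since on that path their coordinates coincide.

\emph{From sheets to symmetries.} Fix $x \in \mathcal Y$, and let $y \in \mathcal Y$. Write $x',y'$ for their images under $\sigma^{p(u_1)}$, and $x'',y''$ for the images of $x',y'$ under $\sigma^{\bar a}$. Lemma \ref{companions} gives a map $\theta$ from a ball in $E_{y'}$ to $E_{x'}$. With the roles of $x$ and $y$ exchanged and with $\Delta = 0$, it also gives a map $\theta''$ from a ball in $E_{x''}$ to $E_{y''}$ that fixes the origin. Put
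\[
\phi_y = \theta \circ (P^{\bar a}_{y'})^{-1} \circ \theta'' \circ P^{\bar a}_{x'}.
\]
The first three maps to be applied fix the origin. So, by Lemmas \ref{along}(1) and \ref{companions}, $\phi_y$ is defined on a ball of radius $\delta^{C\eps}$ in $E_{x'}$. Its derivatives and $(D\phi_y)^{-1}$ are tame. By the choice of $\rho$, its image lies in the inner half of the domain of $\eta_{x'}$.

Since $\chi(\bar a)$ is bounded, $M^{-\bar a}|V$ has tame norm. Hence \eqref{eta} and two applications of \eqref{transition} give
\[
|\eta_{x'} \circ \phi_y - \eta_{x'} - t_y| \leq \delta^{\beta-o(1)},
\]
where, by \eqref{branch} and \eqref{equivariance},
\[
t_y = H_{x'}(\ty_{p(u_1)} - \tx_{p(u_1)}) = M^{p(u_1)-p(u_0)}\big(H^\kappa(\ty_{p(u_0)}) - H^\kappa(\tx_{p(u_0)})\big).
\]
The points $H^\kappa(\ty_{p(u_0)})$, $y \in \mathcal Y$, lie in distinct cubes of side $\delta$. So their $\delta$-neighbourhood has measure at least $\delta^{C\eps}$. Because $u_1-u_0 = \lceil \eps s \rceil$, the map $M^{p(u_1)-p(u_0)}|V$ has tame norm, and its determinant has modulus at least $\delta^{C\eps}$. Therefore the $\delta^{1/2}$-neighbourhood $T$ of $\{t_y : y \in \mathcal Y\}$ has measure at least $\delta^{C\eps}$. For $t \in T$ let $\phi_t = \phi_y$, where $t_y$ is within $\delta^{1/2}$ of $t$. Then
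\[
|\eta_{x'} \circ \phi_t - \eta_{x'} - t| \leq \delta^{\beta/3}.
\]

Rescale the domain of $\eta_{x'}$, by a tame factor, to the unit ball of $\R^w$. The rescaled map is $\beta$-H\"older with a tame constant. Finally let $\eps$ run through the numbers $1/j$. For each $j$, take $m$ so large that $\delta \leq \eps$ and that the tame bounds involving at most $j$ derivatives are smaller than $\delta^{-\eps}$. This produces a $(w,k)$-model, with $\delta^{\beta/3}$ in the role of $\delta$. Lemma \ref{models} gives $w \geq k$.
\end{proof}

We can now show that $g$ is expanding. Suppose that it is not, and let $\mu$ be the measure given by Proposition \ref{bad measure}. Distinct slopes give non-proportional functionals $\chi$, so the corresponding spaces $E_x$ form a direct sum. By Proposition \ref{dimension}, the dimension of this sum is at least $\sum_\kappa \dim V_\kappa = n$. Hence every $\chi_i$ is a positive multiple of one of the functionals $\kappa a_1 + a_2$. Evaluating at $a = (0,1)$, we see that every Lyapunov exponent of $g$ is positive. This contradicts the choice of $\mu$.

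It remains to obtain the smooth conjugacy. For this we quote the main result of \cite{SY}.

\begin{theorem}[Spatzier--Yang]\label{SY}
A genuinely higher rank $C^\infty$ action of $\Z_+^2$ on a compact manifold that contains an expanding map is $C^\infty$ conjugate to an affine action on an infra-nilmanifold.
\end{theorem}

Here \emph{genuinely higher rank} means that there is no rank one factor, even after passing to finite covers and to subsemigroups of finite index. On a torus this holds when $A^iB^j$ has no root of unity as an eigenvalue for any $(i,j) \in \Z^2 \setminus \{0\}$, that is, when every non-trivial element acts ergodically on the natural extension of the linear action.

To check this condition, let $(\alpha,\alpha')$ be a joint eigenvalue such that $\alpha^i\alpha'^j$ is a root of unity. Let $q$ and $q'$ be the moduli of the norms of $\alpha$ and $\alpha'$ from $\mathbb{Q}(\alpha,\alpha')$ to $\mathbb{Q}$. Then $q^iq'^j = 1$. The integers $q$ and $q'$ divide powers of $\det A$ and of $\det B$ respectively, so they are coprime. We have $q>1$ because $\alpha$ is not a unit, and $q'>1$ because $B$ is expanding. Hence $i = j = 0$.

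Theorem \ref{SY} therefore applies to the action generated by $f$ and $g$. An infra-nilmanifold with fundamental group $\Z^n$ is a flat torus, so the conjugacy that it provides is the required diffeomorphism $h$. \qed

\begin{thebibliography}{99}

\bibitem{And}
M.~Andersson.
\newblock Transitivity of conservative toral endomorphisms.
\newblock {\em Nonlinearity}, 29:1047--1055, 2016.

\bibitem{BP}
L.~Barreira and Ya.~Pesin.
\newblock {\em Nonuniform Hyperbolicity}.
\newblock Cambridge University Press, 2007.

\bibitem{BFH}
A.~Brown, D.~Fisher, and S.~Hurtado.
\newblock Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T).
\newblock {\em Ann. of Math.}, 196:891--940, 2022.

\bibitem{BRW}
A.~Brown, F.~Rodriguez Hertz, and Z.~Wang.
\newblock Smooth ergodic theory of $\Z^d$-actions.
\newblock {\em J. Mod. Dyn.}, 19:455--540, 2023.

\bibitem{Cas}
J.~W.~S. Cassels.
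\newblock {\em An Introduction to the Geometry of Numbers}.
\newblock Springer, 1959.

\bibitem{FKS}
D.~Fisher, B.~Kalinin, and R.~Spatzier.
\newblock Global rigidity of higher rank Anosov actions on tori and nilmanifolds.
\newblock {\em J. Amer. Math. Soc.}, 26:167--198, 2013.

\bibitem{KK}
B.~Kalinin and A.~Katok.
\newblock Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori.
\newblock {\em J. Mod. Dyn.}, 1:123--146, 2007.

\bibitem{KKRH}
B.~Kalinin, A.~Katok, and F.~Rodriguez Hertz.
\newblock Nonuniform measure rigidity.
\newblock {\em Ann. of Math.}, 174:361--400, 2011.

\bibitem{KH}
A.~Katok and B.~Hasselblatt.
\newblock {\em Introduction to the Modern Theory of Dynamical Systems}.
\newblock Cambridge University Press, 1995.

\bibitem{KL}
A.~Katok and J.~Lewis.
\newblock Global rigidity results for lattice actions on tori and new examples of volume-preserving actions.
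\newblock {\em Israel J. Math.}, 93:253--280, 1996.

\bibitem{KRH}
A.~Katok and F.~Rodriguez Hertz.
\newblock Measure and cocycle rigidity for certain nonuniformly hyperbolic actions of higher-rank abelian groups.
\newblock {\em J. Mod. Dyn.}, 4:487--515, 2010.

\bibitem{KS}
A.~Katok and R.~Spatzier.
\newblock Invariant measures for higher-rank hyperbolic abelian actions.
\newblock {\em Ergodic Theory Dynam. Systems}, 16:751--778, 1996.

\bibitem{LY}
F.~Ledrappier and L.-S. Young.
\newblock The metric entropy of diffeomorphisms. I.
\newblock {\em Ann. of Math.}, 122:509--539, 1985.

\bibitem{Nak}
I.~Nakai.
\newblock Separatrices for non solvable dynamics on $\mathbb{C},0$.
\newblock {\em Ann. Inst. Fourier}, 44:569--599, 1994.

\bibitem{RSS}
D.~Repov\v{s}, A.~Skopenkov, and E.~\v{S}\v{c}epin.
\newblock $C^1$-homogeneous compacta in $\R^n$ are $C^1$-submanifolds of $\R^n$.
\newblock {\em Proc. Amer. Math. Soc.}, 124:1219--1226, 1996.

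\bibitem{RHW}
F.~Rodriguez Hertz and Z.~Wang.
\newblock Global rigidity of higher rank abelian Anosov algebraic actions.
\newblock {\em Invent. Math.}, 198:165--209, 2014.

\bibitem{Sch}
S.~Schreiber.
\newblock On growth rates of subadditive functions for semiflows.
\newblock {\em J. Differential Equations}, 148:334--350, 1998.

\bibitem{Shub}
M.~Shub.
\newblock Endomorphisms of compact differentiable manifolds.
\newblock {\em Amer. J. Math.}, 91:175--199, 1969.

\bibitem{SY}
R.~Spatzier and L.~Yang.
\newblock Exponential mixing and smooth classification of commuting expanding maps.
\newblock {\em J. Mod. Dyn.}, 11:263--312, 2017.

\bibitem{Tao}
T.~Tao.
\newblock The logarithmically averaged Chowla and Elliott conjectures for two-point correlations.
\newblock {\em Forum Math. Pi}, 4:e8, 2016.

\end{thebibliography}

\end{document}
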